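\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Large solutions for the hyperbolic NLS]{Large solutions for the cubic hyperbolic Schr\"odinger equation, absence of collapse and a scattering criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55}
\keywords{Hyperbolic nonlinear Schr\"odinger equation, blow-up, scattering}

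\begin{abstract}\noindent
We consider the mass-critical hyperbolic Schr\"odinger equation
$$
i\partial_tu+\partial_x\partial_yu=\mu|u|^2u,\quad (t,x,y)\in\R^{1+2},
$$
with $\mu=\pm1$ and arbitrary data in $L^2(\R^2)$.

We prove that a solution is global and scatters unless a fixed amount of its mass is expelled to spatial infinity with unbounded speed. In particular, collapse is impossible: a solution which stays localized in space cannot blow up. Moreover, there are no nonzero localized global solutions, every solution which is bounded in some $H^s$ with $s>0$ scatters, and the self-similar, log-log and pseudo-conformal blow-up rates do not occur. No smallness, symmetry or decay is assumed. We do not decide whether the expulsion can actually happen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the cubic hyperbolic nonlinear Schr\"odinger equation on $\R\times\R^2$:
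\begin{equation}\label{eq:HNLS}
\left\{\aligned
&i\partial_tu+\partial_x\partial_yu=\mu|u|^2u,\\
&u(0,x,y)=u_0(x,y),
\endaligned\right.
\end{equation}
where $u$ is complex-valued and $\mu=\pm1$. We use the null coordinates $x=\frac12(x_1+x_2)$, $y=\frac12(x_1-x_2)$, in which $\partial_{x_1}^2-\partial_{x_2}^2=\partial_x\partial_y$. The equation governs the modulation of gravity waves on deep water and also appears in nonlinear optics, see \cite{SW,SS}. It has the two-parameter scaling symmetry
$$
u(t,x,y)\to(\lambda_1\lambda_2)^{\frac12}u(\lambda_1\lambda_2t,\lambda_1x,\lambda_2y),\qquad \lambda_1,\lambda_2>0,
$$
for which $L^2(\R^2)$ is the critical space. Smooth solutions conserve the mass and the energy,
$$
M=\int|u|^2\,dxdy,\qquad E=\int\Big(\mathrm{Re}\big(\partial_xu\,\overline{\partial_yu}\big)+\frac\mu2|u|^4\Big)\,dxdy .
$$
The quadratic part of $E$ is indefinite, so the energy controls no Sobolev norm, whatever the sign of $\mu$.

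The Strichartz estimates for \eqref{eq:HNLS} are those of the elliptic equation. Hence the problem is locally well-posed in $L^2(\R^2)$ and small solutions scatter, see Ghidaglia and Saut \cite{GS1}. Large solutions are expected to be global and to scatter as well. For the elliptic defocusing equation this is a theorem of Dodson \cite{Do}, whose proof needs the positivity of the energy. For the elliptic focusing equation it is false, because solutions can \emph{collapse}, that is, blow up while staying localized in space \cite{SS}. Collapse is compatible with hyperbolic dispersion, as Ozawa \cite{Oz} showed for the Davey--Stewartson system.

Little is known about large solutions of \eqref{eq:HNLS}. Ghidaglia and Saut \cite{GS2} proved that there are no localized travelling waves. Rogers and Vargas \cite{RV} refined the Strichartz inequality and deduced that a blow-up solution has to concentrate mass. Dodson, Marzuola, Pausader and Spirn \cite{DMPS} developed the profile decomposition. Global existence for Sobolev data was asserted by Totz \cite{To} by means of a modulation argument. The problem is nevertheless treated as open in the later literature, see the survey \cite{SW}, and we do not use \cite{To}.

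In this paper we show that collapse never occurs for \eqref{eq:HNLS}, and that there is only one way in which scattering could fail. Below, $u$ denotes the maximal forward solution, $[0,T)$ is its interval of existence, $S(t)=e^{it\partial_x\partial_y}$, and $(\xi,\eta)$ are the variables dual to $(x,y)$. The same results hold backward in time.

\begin{thm}\label{thm:main}
Let $\mu=\pm1$ and $u_0\in L^2(\R^2)$. There is a constant $c>0$, depending only on $M=\|u_0\|_{L^2}^2$, such that exactly one of the following holds.
\begin{itemize}
\item[(I)] $T=+\infty$, $u\in L^4(\R^+\times\R^2)$, and there exists $u_+\in L^2(\R^2)$ with
$$
\lim_{t\to+\infty}\|u(t)-S(t)u_+\|_{L^2(\R^2)}=0 .
$$
\item[(II)] There is a positive non-decreasing function $N$ on $[0,T)$ with
$$
N(t)\to+\infty\quad\mbox{and}\quad R(t):=\int_0^tN(s)\,ds\to+\infty\qquad\mbox{as }t\to T,
$$
such that, after possibly exchanging $x$ and $y$, for all $t$ close to $T$,
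\begin{align}
\inf_{x_0\in\R}\int_{|x-x_0|\ge cR(t)}|u(t)|^2\,dxdy&\ge c,\label{eq:space}\\
\inf_{\eta_0\in\R}\int_{|\eta-\eta_0|\ge cN(t)}|\hat u(t)|^2\,d\xi d\eta&\ge c.\label{eq:freq}
\end{align}
Moreover, if $T<+\infty$, then $\limsup_{t\to T}(T-t)N(t)=+\infty$.
\end{itemize}
\end{thm}

The point of (II) is that $R(t)\to+\infty$ even when $T$ is finite. A blow-up solution therefore has to send mass to spatial infinity in finite time. When $T=+\infty$ we have $R(t)/t\to+\infty$, so the mass moves faster than in any free wave.

The first consequence rules out collapse ($T<+\infty$). It also rules out solitons, breathers and all other localized global solutions ($T=+\infty$).

\begin{cor}\label{cor:1}
Let $u_0\in L^2(\R^2)$. Suppose that there are times $t_n\to T$ and points $z_n\in\R^2$ such that
$$
\lim_{\rho\to+\infty}\ \sup_n\int_{|(x,y)-z_n|\ge\rho}|u(t_n)|^2\,dxdy=0 .
$$
Then $u\equiv0$.
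\end{cor}

The second consequence concerns more regular data.

\begin{cor}\label{cor:2}
Let $s>0$ and $u_0\in H^s(\R^2)$. Then either $u$ is global and scatters in $H^s(\R^2)$, or $\|u(t)\|_{H^s}\to+\infty$ as $t\to T$. If $T<+\infty$, then
$$
\int_0^T\|u(t)\|_{H^s}^{\frac1s}\,dt=+\infty\quad\mbox{and}\quad\limsup_{t\to T}\,(T-t)^s\|u(t)\|_{H^s}=+\infty .
$$
\end{cor}

For comparison, scaling only gives the lower bound $(T-t)^{-s/2}$, and $(T-t)^{-s}$ is the rate of pseudo-conformal blow-up.

\begin{remark}
We do not exclude (II), so the full conjecture on global existence and scattering is not proved here. An argument excluding it cannot rely on the dispersionless limit alone. Indeed, for $\mu=1$ and $u=\sqrt\varrho\,e^{i\theta}$ that limit reads
$$
\partial_t\varrho+\partial_x(\varrho\,\partial_y\theta)+\partial_y(\varrho\,\partial_x\theta)=0,\qquad \partial_t\theta+\partial_x\theta\,\partial_y\theta+\varrho=0 .
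$$
With $X=e^{-t}x$ and $Y=e^ty$, it is solved on the ellipse $\{\varrho>0\}$ by
$$
\varrho=1-\sqrt2\,(X^2+Y^2)+2XY,\qquad\theta=\tfrac1{\sqrt2}(Y^2-X^2)-t,
$$
and this flow behaves as in (II) with $N(t)=e^t$. This remark is not used below.
\end{remark}

The proof has three ingredients. The first is that the Fourier transform in the null variable $y$ turns \eqref{eq:HNLS} into an exact one-dimensional kinetic equation
$$
\partial_tf+\eta\,\partial_xf=Q,\qquad f=|\mathcal F_yu|^2\ge0,
$$
whose collision term conserves mass and momentum at every point $x$. We can then use the pair functionals of Glimm \cite{Gl} and Bony \cite{Bo}. For Schr\"odinger equations these are the interaction Morawetz functionals of \cite{CKSTT}, in the directional form of Planchon and Vega \cite{PV}.

The second ingredient is a bound for the high frequencies which does not depend on the length of the time interval. Such bounds go back to Dodson \cite{Do}. As in the works of Ifrim and Tataru \cite{IT} and of Su and Zhao \cite{SZ}, we absorb the nonlinear errors of an interaction identity into its own flux, and we record the data by a frequency envelope \cite{Ta}. The bound shows that the frequency can grow to size $N$ only if the solution is outgoing, with outward momentum of size $N$.

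The third ingredient is that this outward momentum is present at every small spatial scale, which is incompatible with the formation of a point mass.

\textbf{Organization of the paper.} Section 2 contains the local theory and the kinetic identities. The collision term is estimated in Section 3, and the high frequencies in Section 4. Section 5 gives the localized virial estimates. The main results are proved in Section 6.

\section{Preliminary}

\subsection{Notations}
We assume $M>0$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends at most on $M$. The letters $\nu,\lambda,N,A$ denote numbers in $2^\Z$, and sums over $\nu$ are dyadic. We put $\langle z\rangle=(1+z^2)^{1/2}$, and $\delta$ is the Dirac mass at the origin. Fourier transforms are unitary.

Fix a smooth even function $\chi$ with $0\le\chi\le1$, $\chi(z)=0$ for $|z|\le1$ and $\chi(z)=1$ for $|z|\ge2$. For $\ell>0$ we set
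$$
\chi_N(z)=\chi\Big(\frac zN\Big),\qquad e_\ell(z)=e^{-|z|/\ell},\qquad \omega_\nu(z)=\frac{z^2}{\nu^2}\Big\langle\frac z\nu\Big\rangle^{-\frac94}.
$$
Note that
\begin{equation}\label{eq:omega}
\omega_\nu(z)\sim\min\Big\{\frac{z^2}{\nu^2},\Big(\frac\nu{|z|}\Big)^{\frac14}\Big\},\qquad\omega_\nu(z)\le\frac{|z|}\nu,\qquad\sum_\nu\omega_\nu(z)\lesssim1 .
\end{equation}

\subsection{Basic lemmas}
The kernel of $S(t)$ is $(2\pi|t|)^{-1}e^{ixy/t}$. Thus the dispersive and Strichartz estimates, and with them the local theory, are the same as in the elliptic case. We recall the following facts, see \cite{CW,GS1,Ta}.

\begin{lem}\label{lem:local}
Let $u_0\in L^2(\R^2)$. Then \eqref{eq:HNLS} has a unique maximal solution $u$ which belongs to $C_tL^2\cap L^4_tL^4\cap L^3_tL^6$ on compact subintervals of $[0,T)$, and its mass is conserved. Moreover:
\begin{itemize}
\item[(i)] On these subintervals $u$ depends continuously on $u_0\in L^2$ in the above norms. The spaces $H^s$, $s>0$, and the Schwartz class are preserved.
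\item[(ii)] There is an absolute constant $\delta_0>0$ such that, if $t_0<T$, $0<\tau<\infty$ and $\|S(t)u(t_0)\|_{L^4([0,\tau]\times\R^2)}\le\delta_0$, then $T>t_0+\tau$.
\item[(iii)] If $u\in L^4([0,T)\times\R^2)$, then $T=+\infty$ and $u$ scatters in $L^2$. It scatters in $H^s$ if $u_0\in H^s$.
\end{itemize}
\end{lem}

We also need the pseudo-conformal symmetry, which follows from a direct computation.

\begin{lem}\label{lem:pc}
Suppose that $T=+\infty$, and define $v$ on $[0,1)\times\R^2$ by
$$
u(t,x,y)=\frac1{1+t}\,e^{\frac{ixy}{1+t}}\,v\Big(\frac t{1+t},\frac x{1+t},\frac y{1+t}\Big).
$$
Then $v$ solves the same equation, has mass $M$, and $\|v\|_{L^4([0,1)\times\R^2)}=\|u\|_{L^4(\R^+\times\R^2)}$.
\end{lem}

\subsection{The kinetic equation and the pair functionals}
Let $\tilde u(t,x,\eta)$ be the Fourier transform of $u$ in $y$. Then $(\partial_t+\eta\partial_x)\tilde u=-i\mu\,\widetilde{|u|^2u}$. Therefore
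\begin{equation}\label{eq:kinetic}
\partial_tf+\eta\,\partial_xf=Q,\qquad\mbox{where}\quad f=|\tilde u|^2,\quad Q=2\mu\,\mathrm{Im}\Big(\overline{\tilde u}\ \widetilde{|u|^2u}\Big).
\end{equation}
We have $\iint f\,dxd\eta=M$. Since $|u|^2u\in L^1_tL^2$ locally in time, $Q$ is integrable in $(t,x,\eta)$ locally in time. Plancherel's identity gives $\int Q\,d\eta=0$. For bounded $\varphi=\varphi(\eta)$,
\begin{equation}\label{eq:one}
\iint\varphi f(t)\,dxd\eta-\iint\varphi f(0)\,dxd\eta=\int_0^t\!\!\iint\varphi\,Q\,dxd\eta ds .
\end{equation}

For functions $a=a(z)$ and $b=b(\eta,\eta')$ we define
$$
I[a,b](t)=\int_{\R^4}a(x-x')\,b(\eta,\eta')\,f(t,x,\eta)f(t,x',\eta')\,dxdx'd\eta d\eta' .
$$
For $a=\delta$ we set $x'=x$ and integrate in $(x,\eta,\eta')$. Inside $I[\cdot,\cdot]$ the letter $h$ always stands for $\eta-\eta'$.

\begin{lem}\label{lem:pair}
For every $t<T$,
\begin{equation}\label{eq:bil}
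\sup_{z\in\R}\int_0^t\!\!\int_{\R^3}|\eta-\eta'|\,f(s,x+z,\eta)f(s,x,\eta')\,dxd\eta d\eta'ds<\infty .
\end{equation}
Let $a$ be bounded, with $a'$ the sum of an $L^1$ function and a multiple of $\delta$. Let $b$ be bounded and continuous, and suppose that $a(-z)b(\eta',\eta)=a(z)b(\eta,\eta')$. Then
\begin{equation}\label{eq:pair}
I[a,b](t)-I[a,b](0)=\int_0^tI[a',hb](s)\,ds+\mathrm{Err}[a,b](t),
\end{equation}
where
$$
\mathrm{Err}[a,b](t)=2\int_0^t\!\!\int_{\R^4}a(x-x')\,b(\eta,\eta')\,Q(s,x,\eta)f(s,x',\eta')\,dxdx'd\eta d\eta'ds .
$$
\end{lem}

\begin{proof}
If $v=S(t)v_0$, then $\tilde v(t,x,\eta)=\tilde v_0(x-t\eta,\eta)$. The map $(t,x)\mapsto(x+z-t\eta,x-t\eta')$ has Jacobian $|\eta-\eta'|$. Hence two free solutions $v,w$ satisfy
$$
\big\||\eta-\eta'|^{\frac12}\,\tilde v(t,x+z,\eta)\,\tilde w(t,x,\eta')\big\|_{L^2_{t,x,\eta,\eta'}}=\|v_0\|_{L^2}\|w_0\|_{L^2}.
$$
By Duhamel's formula and Minkowski's inequality, the corresponding upper bound holds on $[0,t]$ for general $v,w$, with $\|v_0\|_{L^2}$ replaced by $\|v(0)\|_{L^2}+\|(i\partial_t+\partial_x\partial_y)v\|_{L^1_tL^2}$, and similarly for $w$. This proves \eqref{eq:bil}.

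For Schwartz solutions, \eqref{eq:pair} follows from \eqref{eq:kinetic} by integration by parts in $x$ and $x'$. The two terms containing $Q$ are equal by the symmetry of $ab$. In general, we approximate $u_0$ by Schwartz data. By Lemma \ref{lem:local}(i) and the bilinear bound above, $f$ converges in $C_tL^1$, $Q$ converges in $L^1$, and the integrand in \eqref{eq:bil} converges in $L^1$ uniformly in $z$. So every term in \eqref{eq:pair} converges.
\end{proof}

\section{Estimates on the collision term}

We test $Q$ against the following functions.

\begin{definition}
The class $\cT_\nu$ consists of the real functions $\varphi\in C^{1,1}(\R)$ for which there is $\eta_0\in\R$ such that, almost everywhere,
$$
|\varphi^{(j)}(\eta)|\le\nu^{-j}\Big\langle\frac{\eta-\eta_0}\nu\Big\rangle^{-\frac14-j},\qquad j=0,1,2 .
$$
\end{definition}

All translates of $\omega_\nu$ and of $\sgn\cdot\,\omega_\nu$ belong to $C\cT_\nu$ for an absolute constant $C$. We define
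$$
\cQ_\nu(t)=\int_0^t\!\!\int_\R\sup_{\varphi\in\cT_\nu}\Big|\int\varphi(\eta)Q(s,x,\eta)\,d\eta\Big|\,dxds .
$$
If $|a|\le1$ and $b(\cdot,\eta')\in K\cT_\nu$ for every $\eta'$, then
\begin{equation}\label{eq:err}
|\mathrm{Err}[a,b](t)|\le2MK\,\cQ_\nu(t).
\end{equation}
We shall bound $\cQ_\nu$ by the two fluxes
$$
\Phi_\nu(t)=\int_0^tI\big[\delta,|h|\omega_\nu(h)\big]\,ds,\qquad\Phi_{\nu,N}(t)=\int_0^tI\big[\delta,|h|\omega_\nu(h)\kappa_N\big]\,ds,
$$
where
$$
\kappa_N(\eta,\eta')=\chi_N(\eta)\chi_N(\eta')+\min\Big\{1,\frac N{|\eta-\eta'|}\Big\}\le2 .
$$
Both are finite by \eqref{eq:bil}, and non-decreasing in $t$.

\begin{prop}\label{prop:coll}
For all $\nu,N$ and $t<T$,
\begin{equation}\label{eq:coll}
\cQ_\nu(t)\lesssim\Phi_\nu(t)^{\frac12}\,\Phi_{\nu,N}(t)^{\frac12}\lesssim\Phi_\nu(t).
\end{equation}
\end{prop}

\begin{proof}
By the approximation used in Lemma \ref{lem:pair}, we may assume that $u$ is a Schwartz solution. We fix the time and $x$, and drop them from the notation.

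\emph{Step 1. Symmetrization.} We have $Q(\eta)=\frac\mu\pi\iint\Gamma(\eta,h,k)\,dhdk$, where
$$
\Gamma(\eta,h,k)=\mathrm{Im}\Big(\overline{\tilde u(\eta)}\,\tilde u(\eta+h)\,\tilde u(\eta+k)\,\overline{\tilde u(\eta+h+k)}\Big).
$$
This function is symmetric in $(h,k)$ and changes sign under $(\eta,h,k)\mapsto(\eta+h,-h,k)$. Hence
$$
\int\varphi\,Q\,d\eta=\frac\mu{4\pi}\iiint\Delta_{h,k}\varphi(\eta)\,\Gamma(\eta,h,k)\,d\eta dhdk,
$$
with $\Delta_{h,k}\varphi(\eta)=\varphi(\eta)-\varphi(\eta+h)-\varphi(\eta+k)+\varphi(\eta+h+k)$. Put $g_h(\eta)=\big(f(\eta)f(\eta+h)\big)^{1/2}$. Using the symmetry in $(h,k)$ again, we get
\begin{equation}\label{eq:sym}
\Big|\int\varphi\,Q\,d\eta\Big|\lesssim\iiint_{|k|\le|h|}|\Delta_{h,k}\varphi(\eta)|\,g_h(\eta)\,g_h(\eta+k)\,d\eta dkdh .
\end{equation}

\emph{Step 2. Two bounds for fixed $h$.} Let
$$
F(h)=|h|\,\|g_h\|_{L^2}^2,\qquad G(h)=|h|\int\kappa_N(\eta+h,\eta)\,g_h(\eta)^2\,d\eta\le2F(h).
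$$
We claim that
\begin{gather}
\sup_\eta\int_{|k|\le|h|}g_h(\eta+k)\,dk\lesssim G(h)^{\frac12},\label{eq:g1}\\
\iint_{|k|\le|h|}g_h(\eta)\,g_h(\eta+k)\,d\eta dk\lesssim G(h).\label{eq:g2}
\end{gather}
If $|h|\le N$, then $G(h)\ge F(h)$, and both follow from the Cauchy--Schwarz inequality. Let $|h|>N$. Write $g_h=g^{lo}+g^{hi}$, where $g^{lo}$ is the restriction of $g_h$ to the set $\{\min(|\eta|,|\eta+h|)<2N\}$. This set has measure at most $8N$, and outside it $\chi_N(\eta)\chi_N(\eta+h)=1$. Hence
$$
\|g^{lo}\|_{L^1}^2\le8N\|g_h\|_{L^2}^2\le8G(h),\qquad|h|\,\|g^{hi}\|_{L^2}^2\le G(h).
$$
The left side of \eqref{eq:g1} is at most $\|g^{lo}\|_{L^1}+(2|h|)^{1/2}\|g^{hi}\|_{L^2}$. Expanding the product, we see that the left side of \eqref{eq:g2} is at most the square of this quantity. The claim follows.

\emph{Step 3. Bump functions.} Suppose that $\varphi$ is supported in an interval $J$ of length $4\lambda$, and that $|\varphi|\le1$, $|\varphi''|\le\lambda^{-2}$. For $|k|\le|h|\le\lambda$ we use $|\Delta_{h,k}\varphi|\le h^2/\lambda^2$ and \eqref{eq:g2}. For $|h|>\lambda$ we use $|\Delta_{h,k}\varphi|\le4$, and the fact that $\Delta_{h,k}\varphi(\eta)=0$ unless $\eta$ or $\eta+k$ lies in $J\cup(J-h)$. By \eqref{eq:g1}, the integral in $(\eta,k)$ in \eqref{eq:sym} is then
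$$
\lesssim G(h)^{\frac12}\int_{J\cup(J-h)}g_h\,d\eta\lesssim\Big(\frac\lambda{|h|}\Big)^{\frac12}F(h)^{\frac12}G(h)^{\frac12}.
$$
Altogether,
\begin{equation}\label{eq:bump}
\Big|\int\varphi\,Q\,d\eta\Big|\lesssim\int\min\Big\{\frac{h^2}{\lambda^2},\Big(\frac\lambda{|h|}\Big)^{\frac12}\Big\}F(h)^{\frac12}G(h)^{\frac12}\,dh .
\end{equation}

\emph{Step 4. Summation.} Let $\varphi\in\cT_\nu$. A dyadic partition of unity centered at $\eta_0$ gives $\varphi=C\sum_{n\ge0}2^{-n/4}\varphi_n$, where $\varphi_n$ is as in Step 3 with $\lambda=2^n\nu$. By \eqref{eq:omega},
$$
\sum_{n\ge0}2^{-\frac n4}\min\Big\{\frac{h^2}{(2^n\nu)^2},\Big(\frac{2^n\nu}{|h|}\Big)^{\frac12}\Big\}\lesssim\omega_\nu(h).
$$
So \eqref{eq:bump} yields $|\int\varphi\,Q\,d\eta|\lesssim\int\omega_\nu F^{1/2}G^{1/2}\,dh$, uniformly in $\varphi\in\cT_\nu$. We integrate in $x$ and in time, and apply the Cauchy--Schwarz inequality to obtain \eqref{eq:coll}.
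\end{proof}

\section{Estimates on the high frequencies}

We set
$$
P_\nu(t)=I[1,\omega_\nu(h)](t)+\iint\omega_\nu(\eta)f(t,x,\eta)\,dxd\eta,\qquad c_\nu=P_\nu(0).
$$
By \eqref{eq:omega}, $\sum_\nu c_\nu<\infty$. By \eqref{eq:one}, \eqref{eq:pair}, \eqref{eq:err} and \eqref{eq:coll},
\begin{equation}\label{eq:P}
\sup_{s\le t}P_\nu(s)\lesssim c_\nu+\cQ_\nu(t)\lesssim c_\nu+\Phi_\nu(t).
\end{equation}
The main estimate of this section says that a small flux at one frequency controls the flux at all higher frequencies.

\begin{prop}\label{prop:env}
There is $\eps_0=\eps_0(M)\in(0,1)$ with the following property. Let $0<\eps\le\eps_0$ and $t<T$, and suppose that
$$
\iint_{|\eta|\ge N/2}f(0)\,dxd\eta\le\eps,\qquad\Phi_N(t)\le\eps .
$$
Then, with constants independent of $\eps$,
\begin{equation}\label{eq:tail}
\sup_{s\le t}\iint_{|\eta|\ge N}f(s)\,dxd\eta\lesssim\eps,
\end{equation}
and for all $\nu\ge N$,
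\begin{equation}\label{eq:env}
\Phi_\nu(t)+\sup_{s\le t}P_\nu(s)\lesssim c_\nu+\frac{N^2}{\nu^2}.
\end{equation}
\end{prop}

\begin{proof}
We omit the argument $t$. Since $1-\chi_{N/2}\in C\cT_N$, the bound \eqref{eq:tail} follows from \eqref{eq:one}, \eqref{eq:coll} and the conservation of mass.

To prove \eqref{eq:env}, apply \eqref{eq:pair} with $a=\sgn$ and $b=\sgn(h)\omega_\nu(h)$. The time integral in \eqref{eq:pair} is $2\Phi_\nu$. Thus \eqref{eq:err}, \eqref{eq:P} and \eqref{eq:coll} give
$$
\Phi_\nu\lesssim c_\nu+\cQ_\nu\lesssim c_\nu+\Phi_\nu^{\frac12}\Phi_{\nu,N}^{\frac12},
$$
and hence
\begin{equation}\label{eq:red}
\Phi_\nu\lesssim c_\nu+\Phi_{\nu,N}.
\end{equation}
Write $\Phi_{\nu,N}=\Phi^I+\Phi^{II}$ according to the two terms of $\kappa_N$.

\emph{Estimate of $\Phi^I$.} Let $\vartheta_0=\omega_\nu$, $\vartheta_1=\sgn\cdot\,\omega_\nu$, and
$$
b_i(\eta,\eta')=\chi_N(\eta)\chi_N(\eta')\,\vartheta_i(\eta-\eta'),\qquad i=0,1 .
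$$
These functions vanish unless $|\eta'|\ge N$. For such $\eta'$ we write
\begin{equation}\label{eq:split}
b_i(\eta,\eta')=\chi_N(\eta')\,\vartheta_i(\eta-\eta')-\chi_N(\eta')\big(1-\chi_N(\eta)\big)\vartheta_i(\eta-\eta').
\end{equation}
As a function of $\eta$, the first term belongs to $C\cT_\nu$. The second is supported in $|\eta|\le2N$, and there
\begin{equation}\label{eq:height}
N^j\,|\vartheta_i^{(j)}(\eta-\eta')|\lesssim\omega_\nu(\eta'),\qquad j=0,1,2 .
\end{equation}
Indeed, if $|\eta'|\le4\nu$, then \eqref{eq:height} follows from $|\vartheta_i^{(j)}(h)|\lesssim\nu^{-2}|h|^{2-j}$, $|\eta-\eta'|\le3|\eta'|$ and $N\le|\eta'|$. If $|\eta'|>4\nu\ge4N$, then $|\eta-\eta'|\sim|\eta'|$, so that $|\vartheta_i^{(j)}(\eta-\eta')|\lesssim\omega_\nu(\eta')|\eta'|^{-j}$.

Thus the second term in \eqref{eq:split} belongs to $C\omega_\nu(\eta')\cT_N$. We integrate against $f(s,x',\eta')$ and use \eqref{eq:tail}, \eqref{eq:P} and \eqref{eq:coll}. This gives
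$$
|\mathrm{Err}[1,b_0]|+|\mathrm{Err}[\sgn,b_1]|\lesssim\eps\,\cQ_\nu+\cQ_N\sup_{s\le t}P_\nu(s)\lesssim\eps\,(c_\nu+\Phi_\nu).
$$
Now \eqref{eq:pair} with $(a,b)=(1,b_0)$ shows that $I[1,b_0](t)\lesssim c_\nu+\eps\Phi_\nu$. With $(a,b)=(\sgn,b_1)$, the time integral in \eqref{eq:pair} is $2\Phi^I$, and $|I[\sgn,b_1]|\le I[1,b_0]$. Therefore
$$
\Phi^I\lesssim c_\nu+\eps\,\Phi_\nu .
$$

\emph{Estimate of $\Phi^{II}$.} Let $L\ge1$. If $|h|>LN$, then $N/|h|\le1/L$. If $|h|\le LN$, then $\omega_\nu(h)\le h^2/\nu^2\le\langle L\rangle^{9/4}(N^2/\nu^2)\,\omega_N(h)$. Since $\Phi_N\le1$, we get
$$
\Phi^{II}\le\frac1L\Phi_\nu+\langle L\rangle^{\frac94}\frac{N^2}{\nu^2}.
$$

Insert both estimates in \eqref{eq:red}, and choose $L$ large and $\eps_0$ small in terms of $M$. As $\Phi_\nu$ is finite, the terms containing it can be absorbed. Together with \eqref{eq:P}, this proves \eqref{eq:env}.
\end{proof}

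We now fix $\eps=\eps(M)\le\eps_0$. By the Strichartz estimate, we may take it so small that
\begin{equation}\label{eq:eps}
\|\phi\|_{L^2}^2\le2C_0\eps\quad\Longrightarrow\quad\|S(t)\phi\|_{L^4(\R\times\R^2)}\le\tfrac12\delta_0,
\end{equation}
where $C_0$ is the constant in \eqref{eq:tail}.

\begin{definition}\label{def:N}
Choose $N_0$ with $\iint_{|\eta|\ge N_0/2}f(0)\,dxd\eta\le\eps$. For $t<T$, let $N(t)$ be the smallest dyadic number $N\ge N_0$ such that $\Phi_N(t)\le\eps$.
\end{definition}

By \eqref{eq:bil} and dominated convergence, $\Phi_N(t)\to0$ as $N\to\infty$, so $N(t)$ is well defined. It is non-decreasing, and Proposition \ref{prop:env} applies with $N=N(t)$. By minimality,
\begin{equation}\label{eq:min}
\Phi_{N(t)/2}(t)>\eps\qquad\mbox{whenever }N(t)>N_0 .
\end{equation}

The next lemma controls the transport by large relative velocities. Let
$$
X_{\nu,\ell}(t)=I\big[e_\ell,\ |h|\,\mathbf 1_{\{\nu<|h|\le2\nu\}}\big](t).
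$$

\begin{lem}\label{lem:X}
There are functions $r_{\nu,\ell}\ge0$ with $\int_0^Tr_{\nu,\ell}\,dt\lesssim c_\nu$, uniformly in $\ell>0$, such that
$$
X_{\nu,\ell}(t)\le C\frac{N(t)^2}\nu+\ell\,r_{\nu,\ell}(t)\qquad\mbox{whenever }\nu\ge N(t).
$$
\end{lem}

\begin{proof}
The set $J_\nu=\{t<T:N(t)\le\nu,\ N(t)^2\le c_\nu\nu^2\}$ is empty or an interval starting at $0$. Put $r_{\nu,\ell}=\ell^{-1}X_{\nu,\ell}\mathbf 1_{J_\nu}$.

For $t\in J_\nu$ we apply \eqref{eq:pair} with $a=\sgn\cdot(1-e_\ell)$ and $b=\sgn(h)\omega_\nu(h)$. Here $|a|\le1$ and $a'=\ell^{-1}e_\ell$. By \eqref{eq:err}, \eqref{eq:coll} and \eqref{eq:env},
$$
\frac1\ell\int_0^tX_{\nu,\ell}\,ds\lesssim P_\nu(0)+P_\nu(t)+\Phi_\nu(t)\lesssim c_\nu .
$$
This gives the bound for $r_{\nu,\ell}$. If $\nu\ge N(t)$ and $t\notin J_\nu$, then $c_\nu\le N(t)^2/\nu^2$. In this case \eqref{eq:env} gives $X_{\nu,\ell}(t)\lesssim\nu P_\nu(t)\lesssim N(t)^2/\nu$.
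\end{proof}

\section{The localized virial estimates}

We measure the concentration of mass at scale $\ell$ in the variable $x$ by
$$
H_\ell(t)=I[e_\ell,1](t)=\int_{\R^4}e^{-|x-x'|/\ell}\,|u(t,x,y)|^2|u(t,x',y')|^2\,dxdydx'dy' .
$$
It is non-decreasing in $\ell$, and $0\le H_\ell\le M^2$. Since $\int Q\,d\eta=0$, the identity \eqref{eq:pair} gives
\begin{equation}\label{eq:H}
H_\ell(t_1)-H_\ell(t_2)=\frac1\ell\int_{t_1}^{t_2}I[\sgn\cdot\,e_\ell,\,h](t)\,dt .
\end{equation}
Let $\psi_\lambda(h)=h\,(1-\chi_\lambda(h))$, so that $|\psi_\lambda|\le2\lambda$ and $\psi_\lambda\in C\lambda\cT_\lambda$. For a large constant $A$, we define the truncated outward momentum by
$$
V_\ell(t)=I\big[\sgn\cdot\,e_\ell,\ \psi_{AN(t)}(h)\big](t).
$$
Finally, we put
$$
R(t)=\int_0^tN(s)\,ds,\qquad\sigma(t)=N(t)^{-\frac12}\int_0^tN(s)^{\frac32}\,ds\le R(t).
$$

\begin{prop}\label{prop:vir}
Suppose that $N(t)\to+\infty$ as $t\to T$. Then there are constants $A,C_1\ge1$ depending only on $M$, a time $t_0<T$, and a non-increasing function $\gamma$ with $\gamma(t)\to0$ as $t\to T$, such that the following hold for all $\ell\ge r>0$, $t\in[t_0,T)$ and $t_0\le t_1\le t_2<T$:
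\begin{gather}
V_\ell(t)\ge N(t)\Big(\frac\eps2-\frac{C_1\sigma(t)}\ell\Big),\label{eq:V1}\\
\Big|H_\ell(t_1)-H_\ell(t_2)-\frac1\ell\int_{t_1}^{t_2}V_\ell\,dt\Big|\le\frac\eps{16\,\ell}\int_{t_1}^{t_2}N\,dt+\gamma(t_1),\label{eq:V2}\\
|V_\ell(t)|\le C_1N(t),\qquad|V_\ell(t)-V_r(t)|\le C_1N(t)\big(H_\ell(t)-H_r(t)\big).\label{eq:V3}
\end{gather}
\end{prop}

\begin{proof}
In this proof the constants $C$ do not depend on $A$. The bounds \eqref{eq:V3} follow from $|\psi_{AN(t)}|\le2AN(t)$ and $e_\ell\ge e_r$.

Next, $|h-\psi_\lambda(h)|\le|h|\mathbf 1_{\{|h|>\lambda\}}$. So Lemma \ref{lem:X} gives
$$
\big|I[\sgn\cdot\,e_\ell,h](t)-V_\ell(t)\big|\le\sum_{\nu\ge AN(t)}X_{\nu,\ell}(t)\le\frac CAN(t)+\ell\sum_{\nu\ge N(t)}r_{\nu,\ell}(t).
$$
In view of \eqref{eq:H}, this proves \eqref{eq:V2} for large $A$, with $\gamma(t)=C\sum_{\nu\ge N(t)}c_\nu$.

It remains to prove \eqref{eq:V1}. Fix $t$ with $N:=N(t)>N_0$, and let $\lambda=AN$. We apply \eqref{eq:pair} with $a=\sgn\cdot\,e_\ell$, for which $a'=2\delta-\ell^{-1}e_\ell$, and with $b=\psi_\lambda(h)$:
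\begin{equation}\label{eq:four}
\begin{aligned}
V_\ell(t)={}&2\int_0^tI[\delta,h\psi_\lambda]\,ds-\frac1\ell\int_0^tI[e_\ell,h\psi_\lambda]\,ds\\
&+I[a,\psi_\lambda](0)+\mathrm{Err}[a,\psi_\lambda](t).
\end{aligned}
\end{equation}

For $|h|\le\lambda$ we have $h\psi_\lambda(h)=h^2\ge\frac N2|h|\,\omega_{N/2}(h)$ by \eqref{eq:omega}. For $|h|>\lambda$ we have $h\psi_\lambda(h)\ge0$ and $\omega_{N/2}(h)\lesssim\omega_\lambda(h)$. Hence, by \eqref{eq:min}, the first term in \eqref{eq:four} is at least $\eps N-CN\Phi_\lambda(t)$. The last term is $O(\lambda\Phi_\lambda(t))$ by \eqref{eq:err} and \eqref{eq:coll}. By \eqref{eq:env}, the sum of these two terms is at least
$$
\eps N-\frac CAN-C\lambda c_\lambda .
$$

For the second term, we split the range $|h|\le2\lambda$ at time $s$ into $|h|\le N(s)$ and the dyadic pieces $\nu<|h|\le2\nu$ with $N(s)\le\nu\le\lambda$. Lemma \ref{lem:X} yields
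\begin{align*}
\frac1\ell\int_0^tI[e_\ell,h\psi_\lambda]\,ds
&\le\frac C\ell\int_0^tN(s)^2\log\frac{2\lambda}{N(s)}\,ds+C\sum_{\nu\le\lambda}\nu c_\nu\\
&\le\frac{CA^{\frac12}}\ell\,N\sigma(t)+C\sum_{\nu\le\lambda}\nu c_\nu .
\end{align*}
The third term is bounded in absolute value by $I[1,|\psi_\lambda|](0)$. We conclude that
$$
\frac{V_\ell(t)}N\ge\eps-\frac CA-\frac{CA^{\frac12}\sigma(t)}\ell-CA\Big(\sum_{\nu\le\lambda}\frac\nu\lambda\,c_\nu+I\big[1,\lambda^{-1}|\psi_\lambda|\big](0)\Big).
$$
The expression in parentheses does not depend on $\ell$, and it tends to $0$ as $\lambda\to\infty$ by dominated convergence. We first fix $A$ with $C/A\le\eps/4$, and then choose $t_0$ close to $T$. This gives \eqref{eq:V1}.
\end{proof}

\section{Proof of the main results}

\subsection{The case of unbounded frequency}
In this subsection we assume that $N(t)\to+\infty$ as $t\to T$, and we verify alternative (II). The first lemma is the one which excludes collapse.

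\begin{lem}\label{lem:atom}
We have $R(t)\to+\infty$ as $t\to T$.
\end{lem}

\begin{proof}
Suppose not, and let $d(t)=\int_t^TN\,ds$. Then $d(t)\to0$, and $\sigma(t)\to0$ by dominated convergence. By \eqref{eq:V2} and \eqref{eq:V3}, $H_\ell(t)$ has a limit $H_\ell(T)$ for each $\ell>0$. With $C_2=C_1+1$,
\begin{equation}\label{eq:lim}
|H_\ell(t)-H_\ell(T)|\le\frac{C_2\,d(t)}\ell+\gamma(t),\qquad t\ge t_0 .
\end{equation}
Put
$$
\beta=\inf_{\ell>0}H_\ell(T),\qquad B=\frac{64\,C_1C_2}\eps,\qquad\alpha=\frac\eps{8B}\le\frac\eps{32\,C_1},
$$
and fix $\ell$ such that $H_\ell(T)\le\beta+\alpha$.

Let $t$ be close to $T$, and set $r=Bd(t)\le\ell$. For $s\in[t,T)$, we apply \eqref{eq:lim} at the scales $\ell$ and $r$ to obtain
$$
H_\ell(s)-H_r(s)\le\alpha+\frac{2C_2}B+2\gamma(t)\le\frac\eps{8C_1}.
$$
Since $\ell$ is fixed and $\sigma\to0$, \eqref{eq:V1} gives $V_\ell(s)\ge\frac{3\eps}8N(s)$. Then \eqref{eq:V3} transfers this bound to the small scale:
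$$
V_r(s)\ge\frac\eps4N(s),\qquad s\in[t,T).
$$
Now \eqref{eq:V2} at the scale $r$ yields
$$
H_r(t)-H_r(T)\ge\frac{3\eps}{16}\,\frac{d(t)}r-\gamma(t)=\frac32\alpha-\gamma(t).
$$
On the other hand, $H_r(t)-H_r(T)\le H_\ell(t)-\beta$. Letting $t\to T$, we get $\frac32\alpha\le H_\ell(T)-\beta\le\alpha$, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:escape}
There is $c=c(M)>0$ such that \eqref{eq:space} and \eqref{eq:freq} hold for all $t$ close to $T$. If $T<+\infty$, then $\limsup_{t\to T}(T-t)N(t)=+\infty$.
\end{lem}

\begin{proof}
Let $t_0\le t_1\le t<T$. If $\ell\ge4C_1\eps^{-1}\sup_{[t_1,t]}\sigma$, then $V_\ell\ge\frac\eps4N$ on $[t_1,t]$ by \eqref{eq:V1}. So \eqref{eq:V2} gives
\begin{equation}\label{eq:drop}
M^2-H_\ell(t)\ge H_\ell(t_1)-H_\ell(t)\ge\frac{3\eps}{16}\,\frac{R(t)-R(t_1)}\ell-\gamma(t_1).
\end{equation}

Since $\sigma\le R$, we may take $\ell=\ell(t):=4C_1R(t)/\eps$. We fix $t_1$ close to $T$ and use Lemma \ref{lem:atom}. For all $t$ close enough to $T$, we find
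\begin{equation}\label{eq:spread}
M^2-H_{\ell(t)}(t)\ge c_1:=\frac{\eps^2}{32\,C_1}.
\end{equation}
For any $x_0\in\R$ and $\rho>0$, the inequality $1-e_\ell(z)\le\min\{1,|z|/\ell\}$ implies
$$
M^2-H_\ell(t)\le\frac{2M^2\rho}\ell+2M\int_{|x-x_0|\ge\rho}|u(t)|^2\,dxdy .
$$
The choice $\rho=c_1\ell(t)/(4M^2)$ proves \eqref{eq:space}.

Next, let $\ell\to\infty$ in \eqref{eq:V1}. For any $\eta_0\in\R$ and $\rho>0$, we obtain
$$
\frac\eps2N(t)\le I\big[1,|\psi_{AN(t)}|\big](t)\le2M^2\rho+4AMN(t)\iint_{|\eta-\eta_0|\ge\rho}f(t)\,dxd\eta .
$$
The choice $\rho=\eps N(t)/(8M^2)$ and Plancherel's identity in $x$ prove \eqref{eq:freq}.

Finally, suppose that $T<+\infty$ and $N(s)\le K/(T-s)$ on $[0,T)$ for some $K$. Then
$$
\sigma(t)\le N(t)^{-\frac12}\int_0^\infty\min\Big\{N(t),\frac K\tau\Big\}^{\frac32}d\tau=3K .
$$
Thus \eqref{eq:drop} holds with the fixed scale $\ell=12\,C_1K/\eps$, and it shows that $R$ is bounded. This contradicts Lemma \ref{lem:atom}.
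\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
The equation is symmetric in $x$ and $y$. Let $N^*(t)$ be the function given by Definition \ref{def:N} when the two variables are exchanged. If $N$ or $N^*$ is unbounded, then (II) holds by Lemmas \ref{lem:atom} and \ref{lem:escape}. So we assume that $N(t),N^*(t)\le\bar N$ on $[0,T)$, and we prove (I).

\subsubsection{Global existence}
Let $t<T$. Write $u(t)=\phi_1+\phi_2$, where $\hat\phi_1$ is the restriction of $\hat u(t)$ to $[-\bar N,\bar N]^2$. By \eqref{eq:tail} in both variables, $\|\phi_2\|_{L^2}^2\le2C_0\eps$. Hence \eqref{eq:eps} and Bernstein's inequality give
$$
\|S(\cdot)u(t)\|_{L^4([0,\tau]\times\R^2)}\le C\tau^{\frac14}\bar N^{\frac12}+\tfrac12\delta_0\le\delta_0
$$
for some $\tau>0$ independent of $t$. By Lemma \ref{lem:local}(ii), $T=+\infty$.

This argument also proves the following: every solution with a finite maximal time satisfies \eqref{eq:spread} in one of the two null variables, with $\ell(t)\to+\infty$.

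\subsubsection{Scattering}
We first show that $u$ spreads at most linearly in time. Let $\lambda\ge\bar N$. We split the integrand of \eqref{eq:H} into the parts $|h|\le\lambda$ and $|h|>\lambda$, and apply Lemma \ref{lem:X} to the second. This gives
$$
|H_\ell(t)-H_\ell(0)|\lesssim\frac{\lambda t}\ell+\sum_{\nu\ge\lambda}c_\nu .
$$
Here $\lambda$ can be taken arbitrarily large, and $H_\ell(0)\to M^2$ as $\ell\to\infty$. Therefore, for any function $L(t)$,
\begin{equation}\label{eq:ball}
\frac{L(t)}{1+t}\to+\infty\quad\Longrightarrow\quad H_{L(t)}(t)\to M^2\qquad(t\to+\infty).
\end{equation}
The same is true in the variable $y$.

Suppose now that $\|u\|_{L^4(\R^+\times\R^2)}=\infty$. Then the solution $v$ of Lemma \ref{lem:pc} has maximal time $1$. So it satisfies \eqref{eq:spread} in one null variable, say $x$:
$$
M^2-H^v_{\ell(\tau)}(\tau)\ge c_1,\qquad\ell(\tau)\to+\infty\quad\mbox{as }\tau\to1,
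$$
where $H^v$ is the functional $H$ of $v$. With $\tau=t/(1+t)$, a change of variables gives $H^v_\ell(\tau)=H_{(1+t)\ell}(t)$. This contradicts \eqref{eq:ball}. Hence $u\in L^4(\R^+\times\R^2)$, and (I) follows from Lemma \ref{lem:local}(iii).

Finally, in case (I) we have $|\hat u(t)|\to|\hat u_+|$ in $L^2$, so \eqref{eq:freq} cannot hold with $N(t)\to+\infty$. The two alternatives thus exclude each other, and Theorem \ref{thm:main} is proved.

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:1}]
The hypothesis is incompatible with \eqref{eq:space}, so (I) holds. By the dispersive estimate and the density of $L^1\cap L^2$ in $L^2$, the mass of $S(t)u_+$ in a ball of fixed radius tends to zero as $t\to+\infty$, uniformly in the center. The same then holds for $u(t)$, and the hypothesis forces $M=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
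In case (I), $u$ scatters in $H^s$ by Lemma \ref{lem:local}(iii). In case (II), \eqref{eq:freq} gives
$$
\|u(t)\|_{H^s}\ge c^{s+\frac12}N(t)^s
$$
for $t$ close to $T$. All the assertions now follow from the properties of $N$ stated in Theorem \ref{thm:main}.
\end{proof}

\end{document}
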